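\documentclass[10pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\hL}{\widehat{\Lambda}}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Ver}{Vert}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{\Large A dimension-free bound for the secant defect of a projective manifold}
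\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X\subseteq\PP^{N}$ be a nondegenerate projective manifold whose secant variety is not $\PP^{N}$. Lazarsfeld and Van de Ven asked whether its secant defect $\delta$ can exceed $8$. We prove that $\delta\leq 4t+8$, where $t$ is the Gauss defect of a general tangential projection of $X$, computed after removing its vertex. The dimension of $X$ does not enter this bound, and the $E_{6}$-variety attains it. In particular $\delta\leq 8$ if the tangential projection is smooth or is a cone over a smooth variety, or if the secant variety is a cubic hypersurface.
\end{abstract}

\section{\normalsize Introduction}

The ground field is $\mathbb{C}$, and varieties are irreducible. Let $X\subseteq\PP^{N}$ be a nondegenerate smooth projective variety of dimension $n$. Its \textit{secant defect} is $\delta=2n+1-\dim\Sec(X)$. If $\Sec(X)\neq\PP^{N}$, then $X$ projects isomorphically into $\PP^{2n+1-\delta}$, so $\delta$ measures how small the codimension of a manifold which is not linearly normal can be. For a general point $x\in X$, let $W_{x}$ be the \textit{tangential projection} of $X$, that is, its image under the projection from the embedded tangent space at $x$. It is a cone, possibly with empty vertex, over a variety $W'_{x}$ which is not a cone. We write $t(X)$ for the dimension of a general fibre of the Gauss map of $W'_{x}$.

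Zak proved that $\delta\leq\frac{n}{2}$ if $\Sec(X)\neq\PP^{N}$, and he classified the cases of equality \cite{Zak93}. The largest defect known is $8$, for the $E_{6}$-variety $\mathbb{OP}^{2}\subseteq\PP^{26}$, and Lazarsfeld and Van de Ven asked in \cite{LV84} whether a larger one occurs. Most later work concerns manifolds with special entry loci. Divisibility constraints were found by Fujita and Roberts \cite{FR81}, Landsberg \cite{Lan96}, Ohno \cite{Ohn99}, Russo \cite{Rus09} and Nash \cite{Nas14}. Fu showed in \cite{Fu08} that $\delta\leq 2[\log_{2}n]+2$ for LQEL-manifolds other than quadrics. In his study of special birational transformations \cite{Li15}, Li excluded the case $(n,\delta)=(25,9)$ for a class of quadratic QEL-manifolds. The upper bounds for $\delta$ given by these results all grow with $n$.

Our main result is a bound which does not, and which assumes nothing about the entry loci or the equations of $X$.

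\begin{thm}\label{main}
Let $X\subseteq\PP^{N}$ be a nondegenerate smooth projective variety with $\Sec(X)\neq\PP^{N}$. Then
$$\delta\leq 4\,t(X)+8.$$
\end{thm}

For $\mathbb{OP}^{2}$ the tangential projection is a smooth quadric, so equality holds. We obtain a negative answer to the question of Lazarsfeld and Van de Ven whenever $t(X)=0$.

\begin{cor}\label{eight}
Let $X$ be as in Theorem \ref{main}. Then $\delta\leq 4\dim\operatorname{Sing}(W'_{x})+12$, where $\dim\emptyset=-1$. In particular $\delta\leq 8$ in each of the following cases:

$(i)$ $W_{x}$ is smooth, or is a cone over a smooth variety;

$(ii)$ $\Sec(X)$ is a cubic hypersurface.
\end{cor}

Such manifolds need not contain quadrics through their general points. For example, a general section of $\mathbb{OP}^{2}$ by a hypersurface of large degree satisfies $(ii)$ and is of general type. The theorem can also be read on the secant variety itself.

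\begin{cor}\label{gauss}
Let $X$ be as in Theorem \ref{main}, and let $g$ be the dimension of the image of the Gauss map of $\Sec(X)$. Then $5\delta+2g\leq 4n+8$.
\end{cor}

One always has $g\leq 2(n-\delta)$, and the manifolds with equality are those studied in \cite{Ohn99}. For them Corollary \ref{gauss} gives $\delta\leq 8$. The same proof applies to LQEL-manifolds (Corollary \ref{lqel}). We do not settle the question of \cite{LV84} in general: what remains open is the case where $t(X)\geq\frac{\delta-8}{4}>0$.

The idea is to study a complete one-parameter family of entry loci rather than a single one. The Gauss fibres of the tangential projections form a sheaf $\cK$ on the total space of this family. We show that $\cK$ is locally free, even along the singular members, and we compute its Chern character. By Barth's theorem, sheaves coming from $X$ do not vary numerically in the family, in degrees below $\frac{\delta}{2}$. The variation of $\cK$ then turns out to be a sequence of moments of the weight $\tau/\sinh(\pi\tau)$. On the other hand, modulo a sheaf coming from $X$, the rank of $\cK$ is $t(X)+1$, and this imposes a short linear recurrence on these moments. The positivity of the weight rules out such a recurrence.

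Relations between characteristic classes on a single entry locus go back to \cite{FR81}, and to \cite{Nas14} in $K$-theory. The closest use of Barth's theorem that we know is due to Fedorov \cite[\S 2]{Fed26}, who compares Chern characters in degree three on the conormal variety of a manifold with smooth dual.

Section \ref{sec: prelim} collects known facts and a lemma on moments. In Section \ref{sec: families} we construct the family and state Proposition \ref{key}, which describes $\cK$. Granting it, we prove the results above in Section \ref{sec: proofs}. Section \ref{sec: key} contains the proof of Proposition \ref{key}.

\section{\normalsize Preliminaries}\label{sec: prelim}

Throughout, $X\subseteq\PP^{N}=\PP(V)$ is a nondegenerate smooth projective variety of dimension $n$, and $S=\Sec(X)$. Projectivizations parametrize lines. Affine cones carry a hat, and we use one letter for a point and for a vector representing it. The tangent spaces $\hT_{x}\subseteq V$ of $\widehat{X}$ form a subbundle $\cT$ of rank $n+1$ of $V\otimes\OO_{X}$. Put $\cN=(V\otimes\OO_{X})/\cT$, so that $W_{x}\subseteq\PP(\cN_{x})$. The hyperplane class of $X$ is $H$. Cohomology has rational coefficients, and a class of \textit{degree} $j$ is an element of $H^{2j}$.

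\subsection{\normalsize Secant varieties and Gauss maps}

\begin{prop}[Terracini's Lemma]\label{terracini}
For general $x,y\in X$ and general $p\in\langle x,y\rangle$, we have $\hT_{p}S=\hT_{x}+\hT_{y}$. Hence $\dim(\hT_{x}\cap\hT_{y})=\delta$ and $\dim W_{x}=n-\delta$, and the tangent space of $\widehat{W}_{x}$ at the image of $y$ is $(\hT_{x}+\hT_{y})/\hT_{x}$.
\end{prop}

\begin{prop}[\cite{Bar70}]\label{barth}
The restriction $H^{i}(\PP^{N})\to H^{i}(X)$ is an isomorphism for $i\leq\delta-1$.
\end{prop}

Indeed, Barth's theorem gives this for $i\leq 2n-r$ when $X\subseteq\PP^{r}$, and after an isomorphic projection we may take $r=\dim S$.

\begin{prop}[{\cite[Ch. I, \S 2]{Zak93}}]\label{zak}
Let $W$ be a nonlinear projective variety. The closure of a general fibre of its Gauss map is a linear space of dimension at most $\dim\operatorname{Sing}(W)+1$.
\end{prop}

We call these linear spaces the \textit{Gauss fibres} of $W$. If $W$ is a cone with vertex $\Ver(W)$ over $W'$, then its Gauss fibres are the cones over those of $W'$.

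\subsection{\normalsize LQEL-manifolds}

Assume $\delta>0$. Then $X$ is an \textit{LQEL-manifold} if two general points $x,y$ lie on a $\delta$-dimensional quadric $Q_{x,y}\subseteq X$. This quadric is unique and smooth, and $\delta=n$ only if $X$ is a quadric; see \cite[\S 1]{Rus09}. Every QEL-manifold with $\delta>0$ is an LQEL-manifold.

\subsection{\normalsize A lemma on moments}

Put $\varphi(h)=(1+e^{h})^{-1}$.

\begin{lem}\label{moments}
Let $a,b,g$ be real numbers with $g\neq 0$, and put $\psi=b+a\varphi-g\varphi'$. Let $\ell$ be the linear form on $\mathbb{C}[z]$ with $\ell(z^{j})=\psi^{(j)}(0)$. Let $P$ be a polynomial of degree $\rho$ such that $\ell(z^{k}P)=0$ for $1\leq k\leq\rho+1$. Then every root of $P$ has real part $0$.
\end{lem}

\begin{proof}
Consider the positive weight $\omega(\tau)=\tau/(2\sinh\pi\tau)$ on $\mathbb{R}$. Its Fourier transform is classical:
$$\int e^{i\tau h}\omega(\tau)\,d\tau=\frac{1}{4\cosh^{2}(h/2)}=-\varphi'(h).$$
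Thus $\psi'(h)=\int(gi\tau-a)e^{i\tau h}\omega(\tau)\,d\tau$, and for every polynomial $f$ we get
$$\ell(zf)=\int f(i\tau)(gi\tau-a)\,\omega(\tau)\,d\tau .$$
So the polynomial $w(\tau)=(gi\tau-a)P(i\tau)$, which has degree $\rho+1$, is orthogonal for $\omega$ to all polynomials of degree at most $\rho$. Let $\tau_{0}$ be a root of $w$, and write $w=(\tau-\tau_{0})v$. Testing against $\overline{v}$ gives $\int(\tau-\tau_{0})|v|^{2}\omega\,d\tau=0$. Hence $\tau_{0}$ is real.
\end{proof}

\section{\normalsize Families of entry loci}\label{sec: families}

Let $Y$ be the blow-up of $X\times X$ along the diagonal. Secant and tangent lines define a subbundle $\cL\subseteq V\otimes\OO_{Y}$ of rank $2$. Put $J=\PP(\cL)$, and write its points as $(x,y,p)$. We have projections $e_{1},e_{2}:J\to X$ and $\sigma:J\to S$. The morphism $e_{1}$ is smooth with irreducible fibres. Let $E\subseteq J$ be the preimage of the exceptional divisor, and let $\eta$ be the class of $\sigma^{*}\OO(1)$. The involution $\iota$ exchanging $x$ and $y$ has fixed locus $E$. Since the Pl\"ucker coordinates $x\wedge y$ generate the ideal of the diagonal, on $J$ we have
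\begin{equation}\label{detL}
\det\cL=-e_{1}^{*}H-e_{2}^{*}H+E.
\end{equation}

\subsection{\normalsize Admissible pairs}

\begin{defi}\label{admissible}
Let $\Pi$ be a rational map from $J$ to a Grassmannian of subspaces of $V$, which is invariant under $\iota$ and constant on each irreducible component of a general fibre of $\sigma$. Let $K^{0}$ be a rational map assigning to $x\in X$ a proper subspace $K^{0}_{x}\subsetneq\cN_{x}$. The pair $(\Pi,K^{0})$ is \textit{admissible} if the following hold at a general point $(x,y,p)$:

$(a)$ $x,y\in\Pi$, and $\Pi\subsetneq\hT_{x}+\hT_{y}$;

$(b)$ $\hT_{x}\cap\hT_{y}\subseteq\Pi$, and $\Pi=(\Pi\cap\hT_{x})+(\Pi\cap\hT_{y})$;

$(c)$ $K^{0}_{x}$ is contained in $K_{x}:=(\Pi+\hT_{x})/\hT_{x}$.

\noindent The \textit{rank} of the pair is $\rho=\dim K_{x}-\dim K^{0}_{x}$.
\end{defi}

Note that $K_{x}$ depends on $(x,y,p)$, whereas $K^{0}_{x}$ depends on $x$ alone. As $X$ is nondegenerate, the class of $y$ lies in $K_{x}\setminus K^{0}_{x}$, so $\rho\geq 1$. By $(a)$ and $(b)$, $X$ is not linear, so $x$ and $y$ are independent modulo $\hT_{x}\cap\hT_{y}$. This gives $\delta+2\leq\dim\Pi<2n+2-\delta$, whence $\delta<n$. Finally, $(b)$ implies that
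\begin{equation}\label{saturated}
v_{1}\in\hT_{x},\quad v_{2}\in\hT_{y},\quad v_{1}-v_{2}\in\Pi\quad\Longrightarrow\quad v_{1},v_{2}\in\Pi .
\end{equation}

We will prove the following.

\begin{thm}\label{general}
If $X$ has an admissible pair of rank $\rho$, then $\delta\leq 4\rho+4$.
\end{thm}

The link with Theorem \ref{main} is given by the next proposition.

\begin{prop}\label{gauss pair}
Assume $S\neq\PP^{N}$. Let $\PP(\Pi)$ be the Gauss fibre of $S$ through $p$, and let $\PP(K^{0}_{x})=\Ver(W_{x})$. Then $(\Pi,K^{0})$ is admissible of rank $t(X)+1$, and $\dim\Pi=\delta+2\dim K_{x}$.
\end{prop}

\begin{proof}
Both $S$ and $W_{x}$ are nondegenerate proper subvarieties of their ambient spaces, so neither is linear. In particular $\Pi\neq\hT_{p}S$ and $K^{0}_{x}\neq\cN_{x}$.

The sum map $\alpha:\widehat{X}\times\widehat{X}\to\widehat{S}$ is a submersion at a general point $(x,y)$. By Proposition \ref{terracini}, its composite with the Gauss map of $\widehat{S}$ is $U(x,y)=\hT_{x}+\hT_{y}$. Since $U$ does not change when $x$ and $y$ are rescaled separately, $x$ and $y$ lie in $\Pi$. This proves $(a)$. The same holds for all points of $\alpha^{-1}(\Pi)$ near $(x,y)$, so that locally $\alpha^{-1}(\Pi)\subseteq\Pi\times\Pi$. Passing to tangent spaces, we find
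$$\ker dU=\{(v_{1},v_{2})\in\hT_{x}\oplus\hT_{y}\mid v_{1}+v_{2}\in\Pi\}=(\Pi\cap\hT_{x})\oplus(\Pi\cap\hT_{y}).$$
This proves $(b)$.

Now fix $x$. The map $y\mapsto U(x,y)/\hT_{x}$ is the composite of the projection $\widehat{X}\dashrightarrow\widehat{W}_{x}$, which is a submersion at $y$, with the Gauss map of $\widehat{W}_{x}$. Its differential has kernel $\Pi\cap\hT_{y}$. By $(b)$, the image of $\Pi\cap\hT_{y}$ in $\cN_{x}$ is $K_{x}$. Hence $\PP(K_{x})$ is the Gauss fibre of $W_{x}$ through the image of $y$. This gives $(c)$ and $\rho=t(X)+1$.

The spaces $\Pi\cap\hT_{x}$ and $\Pi\cap\hT_{y}$ both have dimension $\dim\Pi-\dim K_{x}$. They span $\Pi$ and meet in dimension $\delta$, which gives the last assertion.
\end{proof}

\subsection{\normalsize A one-parameter family}

\emph{Until the proof of Theorem \ref{general} is complete, and again in Section \ref{sec: key}, we fix an admissible pair $(\Pi,K^{0})$ of rank $\rho$, we assume $\delta\geq 9$, and we put $q=[\frac{\delta-1}{2}]$.}

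Let $\Lambda\subseteq\PP^{N}$ be a general linear subspace of codimension $\dim S-1=2n-\delta$. It does not meet $X$, since $\delta<n$. Put
$$C=\Lambda\cap S,\qquad M=\sigma^{-1}(\Lambda),\qquad R=E\cap M.$$
We use the theorems of Kleiman and Bertini (\cite{Kle74}, \cite[\S 1]{FL81}) in the following form. Fix a variety $Z$ with a morphism to $S$. Then the preimage of $\Lambda$ in $Z$ is empty or has the expected dimension. It is irreducible if $Z$ dominates $S$, and the morphism is transversal to $\Lambda$ if $Z$ is smooth.

Thus $M$ is a smooth variety of dimension $\delta+1$, fibred over the curve $C$, and $R$ is a smooth divisor on $M$. A general point of $M$ is a general point of $J$. The map $\Pi$ factors through the Stein factorization of $M\to C$, which is a smooth curve. So it defines an $\iota$-invariant subbundle of $V\otimes\OO_{M}$, again denoted by $\Pi$, which is pulled back from that curve. Hence on $M$ we have
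$$\eta^{2}=0,\qquad \ch(\Pi)=\dim\Pi+b\eta\quad\text{for some } b\in\QQ.$$
From now on $H$, $\cT$ and $\cN$ also denote their pull-backs to $M$ by $e_{1}$.

\begin{lem}\label{family}
$(i)$ On $M$ we have $e_{2}^{*}H=H$ and $R=H-\eta$.

$(ii)$ The morphism $(e_{1},\sigma):M\to X\times C$ is finite.

$(iii)$ For $1\leq j\leq q$, the classes $H^{j}$ and $H^{j-1}\eta$ are linearly independent in $H^{2j}(M)$.

$(iv)$ The involution $\iota$ acts trivially on $H^{2j}(M)$ for $j\leq q$.
\end{lem}

\begin{proof}
$(i)$ On $M$ the point $p$ is never equal to $x$, so $\cL=\OO(-\eta)\oplus e_{1}^{*}\OO(-1)$. The same holds with $e_{2}$ in place of $e_{1}$. Now apply (\ref{detL}).

$(ii)$ The points $x$ and $p$ determine the line, and this line is not contained in $X$.

$(iii)$ By $(ii)$, $H^{\delta}\eta>0$. Multiply a linear relation first by $H^{\delta-j}\eta$, and then by $H^{\delta+1-j}$.

$(iv)$ By $(i)$ and $(ii)$, the effective divisor $R$ is ample over $C$. Since $C$ is a union of two affine open sets, so is $M\setminus R$. The cohomology of an affine variety vanishes above its dimension, so the Mayer--Vietoris sequence gives $H^{i}(M\setminus R)=0$ for $i>\delta+2$. By Poincar\'e duality, $H^{i}(M,R)=0$ for $i\leq\delta-1$. In this range $H^{i}(M)\to H^{i}(R)$ is therefore injective, and $\iota$ is the identity on $R$.
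\end{proof}

Let $\cK\subseteq\cN$ be the saturated subsheaf on $M$ whose fibre at a general point is $K_{x}$. We have no control on the singular fibres of $M\to C$. The next proposition says that none is needed. Its proof is postponed to Section \ref{sec: key}.

\begin{prop}\label{key}
The sheaf $\cK$ is locally free, and it is a subbundle of $\cN$ along a general fibre of $M\to C$. Moreover, there is $\lambda\in\QQ$ such that
$$\ch(\cK\oplus\cT)+e^{-R}\,\iota^{*}\ch(\cK\oplus\cT)=\ch(\Pi)+(\dim S+1+\lambda\eta)\,e^{-R}.$$
\end{prop}

\section{\normalsize Proofs of the main results}\label{sec: proofs}

\subsection{\normalsize Chern classes of $\cK$}

Put $g=\dim S+1-\dim\Pi$, which is positive by Definition \ref{admissible}$(a)$, and put $a=\lambda-b$. Let $\psi$ and $\ell$ be as in Lemma \ref{moments}, and write $\ell_{j}=\ell(z^{j})$.

\begin{lem}\label{chern}
There is a polynomial $c^{0}\in\QQ[H]$ such that, in degrees at most $q$,
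$$c(\cK)=c^{0}(H)\Big(1+\eta\sum_{j\geq 0}(-1)^{j}\ell_{j}H^{j}\Big).$$
\end{lem}

\begin{proof}
We compute in degrees at most $q$. By Lemma \ref{family}$(iv)$ we may drop $\iota^{*}$ in Proposition \ref{key}. Dividing by $1+e^{-R}$ gives
$$\ch(\cK)=-\ch(\cT)+\ch(\Pi)+(g+a\eta)\,\varphi(R).$$
By Proposition \ref{barth}, $\ch(\cT)$ is a polynomial in $H$. Since $R=H-\eta$ and $\eta^{2}=0$, we have $\varphi(R)=\varphi(H)-\eta\varphi'(H)$. So $\ch(\cK)$ is the sum of a polynomial in $H$ and of $\eta\,\psi(H)=\eta\sum_{j}\ell_{j}H^{j}/j!$. Substitute this into $c=\exp\big(\sum_{j\geq 0}(-1)^{j}j!\,\ch_{j+1}\big)$.
\end{proof}

\subsection{\normalsize Removing $K^{0}$}

The spaces $K^{0}_{x}$ need not form a vector bundle on $X$. Choose a birational morphism $\mu:\widetilde{X}\to X$, with $\widetilde{X}$ smooth and projective, such that they extend to a subbundle $\cK^{0}\subseteq\mu^{*}\cN$. This choice is made before that of $\Lambda$. Put
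$$\theta=\mu_{*}\big(c(\cK^{0})^{-1}\big)\in H^{*}(X).$$
By Proposition \ref{barth}, $\theta$ is a polynomial in $H$ in degrees at most $q$. Define $u_{0}=1,u_{1},\ldots,u_{q}\in\QQ$ by $c^{0}\theta=\sum u_{j}H^{j}$ in these degrees.

\begin{lem}\label{rank}
$(i)$ The component of degree $j$ of $c(\cK)\,\theta$ vanishes for $\rho<j\leq q$.

$(ii)$ $u_{1}>0$.
\end{lem}

\begin{proof}
The variety $\widetilde{J}=J\times_{X}\widetilde{X}$, formed using $e_{1}$, is smooth and irreducible. So is the preimage $\widetilde{M}$ of $\Lambda$ in $\widetilde{J}$, and the morphism $\nu:\widetilde{M}\to M$ is birational. Push-forward commutes with the flat pull-back $e_{1}^{*}$ and with proper intersection with $\Lambda$ (see \cite[\S 1.7, \S 6.2]{Ful98}). Hence, writing $\cK^{0}$ also for its pull-back to $\widetilde{M}$,
\begin{equation}\label{push}
\nu_{*}\big(c(\nu^{*}\cK)\,c(\cK^{0})^{-1}\big)=c(\cK)\,\theta .
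\end{equation}

By Definition \ref{admissible}$(c)$ there is a rational homomorphism $\cK^{0}\dashrightarrow\nu^{*}\cK$ compatible with the inclusions into $\nu^{*}\cN$. Let $D\subseteq\widetilde{M}$ be its divisor of poles. We claim that $\nu(D)$ has codimension greater than $q$ in $M$.

The divisor $D$ lies over the locus where $\cK$ is not a subbundle of $\cN$. This locus has codimension at least $2$ because $\cK$ is saturated, and it does not dominate $C$ by Proposition \ref{key}. So a component of $D$ does not dominate $C$, and it is a component of the preimage of some prime exceptional divisor $F$ of $\mu$. Suppose that $\mu(F)$ has codimension $k\leq q$. By Proposition \ref{barth} its class is a positive multiple of $H^{k}$. It therefore meets the $\delta$-dimensional set $e_{1}(\sigma^{-1}(p))$ for general $p\in S$. Thus the irreducible variety $J\times_{X}F$ dominates $S$. It follows that the preimage of $F$ in $\widetilde{M}$ is irreducible and dominates $C$, a contradiction. So $\mu(F)$ has codimension greater than $q$. The same is true of its preimage in $J$, and hence of its preimage in $M$. This proves the claim.

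$(i)$ Outside $D$, the map $\cK^{0}\to\nu^{*}\cK$ is injective on fibres, since its composite with $\nu^{*}\cK\to\nu^{*}\cN$ is. Its cokernel $\overline{\cK}$ is a vector bundle of rank $\rho$ there. By (\ref{push}), the components of degree $j>\rho$ of $c(\cK)\theta$ vanish on $M\setminus\nu(D)$. By the claim, restriction from $M$ to this open set is injective in degrees at most $q$.

$(ii)$ Let $\Phi$ be a connected component of a general fibre of $M\to C$, lying over $p$, and let $\widetilde{\Phi}=\nu^{-1}(\Phi)$. Then $\widetilde{\Phi}$ is a smooth variety, birational to $\Phi$ and disjoint from $D$. On $\widetilde{\Phi}$ the vectors of $\Pi$ give sections of $\overline{\cK}$ which generate it at a general point. The section given by $p$ is nonzero, because $p$ is a nonzero multiple of $y$ modulo $\hT_{x}$. It vanishes along $\nu^{*}R$, because $p\in\hT_{x}$ on $R$ and $\cK$ is a subbundle of $\cN$ along $\Phi$. Completing this section to a generic frame, we see that $c_{1}(\overline{\cK})-\nu^{*}R$ is effective on $\widetilde{\Phi}$. As $\eta$ is trivial on $\Phi$, formula (\ref{push}) gives
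$$u_{1}\,H^{\delta}\cdot\Phi=c_{1}(\overline{\cK})\cdot\nu^{*}H^{\delta-1}\cdot\widetilde{\Phi}\ \geq\ R\cdot H^{\delta-1}\cdot\Phi=H^{\delta}\cdot\Phi>0.\qedhere$$
\end{proof}

\subsection{\normalsize Conclusion}

\begin{proof}[Proof of Theorem \ref{general}]
Suppose that $\delta\geq 4\rho+5$. Then $\delta\geq 9$ and $q\geq 2\rho+2$. By Lemma \ref{chern}, in degrees at most $q$ we have
$$c(\cK)\,\theta=\Big(\sum_{i}u_{i}H^{i}\Big)\Big(1+\eta\sum_{j}(-1)^{j}\ell_{j}H^{j}\Big).$$
Apply Lemma \ref{rank}$(i)$ and Lemma \ref{family}$(iii)$. The coefficients of $H^{j}$ give $u_{j}=0$ for $\rho<j\leq q$. The coefficients of $H^{m}\eta$ then give
$$\sum_{i=0}^{\rho}(-1)^{i}u_{i}\,\ell_{m-i}=0\qquad\text{for }\rho\leq m\leq q-1 .$$
Put $P(z)=\sum_{i=0}^{\rho}(-1)^{i}u_{i}z^{\rho-i}$. These equations say that $\ell(z^{k}P)=0$ for $0\leq k\leq q-1-\rho$, and $q-1-\rho\geq\rho+1$. By Lemma \ref{moments}, the roots of $P$ have real part $0$. Their sum is the real number $u_{1}$, so $u_{1}=0$. This contradicts Lemma \ref{rank}$(ii)$.
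\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{general} to the pair of Proposition \ref{gauss pair}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{eight}]
By Proposition \ref{zak}, $t(X)\leq\dim\operatorname{Sing}(W'_{x})+1$. This gives the inequality and case $(i)$.

In case $(ii)$, let $F$ be the symmetric trilinear form defining $S$. Since $S$ contains all secant lines, $F(x,x,y)=F(x,y,y)=0$ for all $x,y\in\widehat{X}$. As $\widehat{X}$ spans $V$, we get $F(x,x,\cdot)=0$, and by differentiating $F(x,\hT_{x},\cdot)=0$. So $F(x,\cdot,\cdot)$ is a quadratic form on $\cN_{x}$. It vanishes on $W_{x}$, and it is nonzero for general $x$. Now $W_{x}$ is a nonlinear hypersurface in $\PP(\cN_{x})$, so it is a quadric, and $(i)$ applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gauss}]
Take the pair of Proposition \ref{gauss pair} and put $k=\dim K_{x}$. The image of the Gauss map of $S$ has dimension $g=\dim S+1-\dim\Pi=2(n+1-\delta-k)$. Since $\rho\leq k$, Theorem \ref{general} gives $\delta\leq 4k+4=4n+8-4\delta-2g$.
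\end{proof}

Theorem \ref{general} does not require $S\neq\PP^{N}$. Its simplest case is the bound predicted by the conjectural classification of \cite[Rmk. 3.8]{IR08}.

\begin{cor}\label{lqel}
An LQEL-manifold which is not a quadric has $\delta\leq 8$.
\end{cor}

\begin{proof}
Let $\PP(\Pi)$ be the span of $Q=Q_{x,y}$, and let $K^{0}=0$. The secant lines of $Q$ through $p$ form the component of $\sigma^{-1}(p)$ through $(x,y,p)$. By the uniqueness of the quadric, $\Pi$ is constant on this component. The spaces $\hT_{x}Q$ and $\hT_{y}Q$ are distinct hyperplanes of $\Pi$. So they span $\Pi$, and their intersection has dimension $\delta$ and equals $\hT_{x}\cap\hT_{y}$. Since $\delta<n$, we have $\Pi\neq\hT_{x}+\hT_{y}$. Thus the pair is admissible of rank $1$.
\end{proof}

\begin{rmk}
The base locus of a special birational transformation of type $(2,b)$, $b\geq 2$, from a projective space to a prime Fano manifold is a QEL-manifold whose secant variety is a hypersurface \cite[\S 3.1]{Li15}. Its secant defect is therefore at most $8$. The case $(n,\delta)=(25,9)$ of \cite[\S 5]{Li15} is excluded with no assumption on the equations of the manifold.
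\end{rmk}

\section{\normalsize Proof of Proposition \ref{key}}\label{sec: key}

We treat the two points $x$ and $y$ together. The resulting sheaf is obtained from vector bundles by saturating a sheaf of rank one, and this is why it is locally free. In this section, vector spaces also denote the corresponding trivial bundles on $M$.

\subsection{\normalsize Sheaves of pairs}

The fixed locus of $\iota$ on $M$ is the smooth divisor $R$. Hence $B=M/\iota$ is smooth, and $\pi:M\to B$ is a flat double cover branched along $R$. For a coherent sheaf $\cF$ on $M$ put $\cF^{[2]}=\pi^{*}\pi_{*}\cF$. This functor is exact, and it preserves torsion-free sheaves. Over any open subset of $B$, the sheaf $\cF$ is locally free if and only if $\cF^{[2]}$ is. Indeed, $\pi$ is faithfully flat, and since $M$ and $B$ are smooth, each of $\cF$ and $\pi_{*}\cF$ is locally free exactly when $\cF$ is maximal Cohen--Macaulay.

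The scheme $M\times_{B}M$ consists of two copies of $M$ glued along $R$. So for $\cF$ locally free, $\cF^{[2]}$ is the sheaf of pairs $(f_{1},f_{2})\in\cF\oplus\iota^{*}\cF$ which agree on $R$, and there is an exact sequence
\begin{equation}\label{pairs}
0\to(\iota^{*}\cF)(-R)\to\cF^{[2]}\to\cF\to 0 .
\end{equation}
The difference $(v_{1},v_{2})\mapsto v_{1}-v_{2}$ is a surjection $d:V^{[2]}\to V(-R)$. It restricts to a surjection $\Pi^{[2]}\to\Pi(-R)$ with kernel $\Pi$. For $m\in M$, let $I_{m}\subseteq V$ be the image under $d$ of the fibre at $m$ of the subbundle $\cT^{[2]}\subseteq V^{[2]}$.

\begin{lem}\label{transversal}
$(i)$ $I_{m}+\hL=V$ for every $m\in M$.

$(ii)$ If $p\in C$ is general, then $I_{m}\supseteq\hT_{p}C$ for every $m\in M$ over $p$.
\end{lem}

\begin{proof}
Let $m=(x,y,p)$. We claim that $\PP(I_{m})$ contains $p$ and the tangent directions in the image of the differential at $m$ of $\sigma$ if $m\notin R$, and of $\sigma|_{E}$ if $m\in R$.

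If $m\notin R$, then $I_{m}=\hT_{x}+\hT_{y}$ and the claim is clear. Let $m\in R$, and let $v$ be the corresponding tangent direction at $x$. Choose local coordinates on $X$ and a local lift $f$ of the inclusion to $V$. Then $f$ and its partial derivatives $f_{1},\ldots,f_{n}$ form a frame of $\cT$. Let $\varepsilon$ be a local equation of $R$, normalized so that $y=x+\varepsilon v$ in these coordinates. If $s$ is a member of the frame, then $(\varepsilon s(x),0)$ and $(s(x),s(y))$ are sections of $\cT^{[2]}$. Their images under $\varepsilon^{-1}d$ take the values $s(x)$ and $-\partial_{v}s(x)$ at $m$. So $I_{m}$ contains $\hT_{x}$ and the vectors $\sum_{j}v_{j}f_{ij}(x)$. On $E$, the map $\sigma$ is locally $(x,v,\beta)\mapsto\beta f(x)+\sum_{j}v_{j}f_{j}(x)$, and its derivatives lie in the span of these. This proves the claim.

Now $(i)$ holds because $\sigma$ and $\sigma|_{E}$ are transversal to $\Lambda$, and $(ii)$ holds because $M\to C$ and $R\to C$ are smooth over a general point.
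\end{proof}

\subsection{\normalsize Local freeness}

Consider the following subbundles of $V^{[2]}$:
$$\mathcal{E}=d^{-1}\big(\hL(-R)\big),\qquad \cA=\cT^{[2]}\cap\mathcal{E},\qquad \cP_{0}=\Pi^{[2]}\cap d^{-1}\big(\OO(-\eta-R)\big),$$
where $\OO(-\eta)\subseteq\Pi\cap\hL$ is the line spanned by $p$. That $\cA$ is a subbundle follows from Lemma \ref{transversal}$(i)$, which also gives an isomorphism $\mathcal{E}/\cA\cong V^{[2]}/\cT^{[2]}=\cN^{[2]}$. We have exact sequences
\begin{equation}\label{A}
0\to\cA\to\cT^{[2]}\to(V/\hL)(-R)\to 0,
\end{equation}
\begin{equation}\label{P0}
0\to\Pi\to\cP_{0}\to\OO(-\eta-R)\to 0 .
\end{equation}

At a general point $(x,y,p)$ of $M$, the map $d$ sends $\cA$ onto the $2$-dimensional space $\hT_{p}S\cap\hL=\hT_{p}C$. By (\ref{saturated}), the elements of $\cA$ sent to multiples of $p$ are exactly those which lie in $\cP_{0}$. Hence the image of $\cA$ in $\mathcal{E}/\cP_{0}$ has rank one. Let $\cM$ be its saturation. It is a reflexive sheaf of rank one on a smooth variety, so it is a line bundle. Let $\cP\subseteq\mathcal{E}$ be the preimage of $\cM$. Then $\cP$ is saturated in $\mathcal{E}$, and it is locally free by the exact sequence
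\begin{equation}\label{P}
0\to\cP_{0}\to\cP\to\cM\to 0 .
\end{equation}
The inclusion $\cA\to\cP$ is injective on fibres, because $\cA\to\mathcal{E}$ is. So $\cP/\cA$ is a locally free saturated subsheaf of $\cN^{[2]}$.

\begin{lem}\label{free}
We have $\cP/\cA=\cK^{[2]}$. In particular, $\cK$ is locally free.
\end{lem}

\begin{proof}
The quotient $\cN^{[2]}/\cK^{[2]}=(\cN/\cK)^{[2]}$ is torsion-free. So both sides are saturated in $\cN^{[2]}$, and it is enough to compare them at a general point. There $\cK^{[2]}$ is the image of $\Pi\oplus\Pi$ in $\cN_{x}\oplus\cN_{y}$, and $\cP/\cA$ is the image of $\cP_{0}\subseteq\Pi\oplus\Pi$. Let $v_{1},v_{2}\in\Pi$. By Definition \ref{admissible}$(b)$ we can write $v_{1}-v_{2}=w_{1}-w_{2}$ with $w_{1}\in\Pi\cap\hT_{x}$ and $w_{2}\in\Pi\cap\hT_{y}$. Then $(v_{1}-w_{1},v_{2}-w_{2})$ lies in $\cP_{0}$ and has the same image as $(v_{1},v_{2})$.
\end{proof}

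Over a general point $p\in C$, the map $d$ sends $\cM$ into the line bundle $(\hT_{p}C/\mathbb{C}p)(-R)$, which is a subbundle of the quotient $(\hL/\OO(-\eta))(-R)$ of $\mathcal{E}/\cP_{0}$. By Lemma \ref{transversal}$(ii)$, $\cA$ maps onto this line bundle at every point of the fibre. Therefore
\begin{equation}\label{Mfibre}
\cM\cong\OO(-R)\quad\text{on a general fibre of } M\to C,
\end{equation}
and $\cM$ is a subbundle of $\mathcal{E}/\cP_{0}$ along that fibre. So $(\cN/\cK)^{[2]}=\mathcal{E}/\cP$ is locally free along it, and hence so is $\cN/\cK$. This proves the first assertion of Proposition \ref{key}.

\subsection{\normalsize The Chern character}

We have $\dim(V/\hL)=\dim S-1$. Lemma \ref{free} and the sequences (\ref{A}), (\ref{P0}), (\ref{P}) give
\begin{equation}\label{chsum}
\ch(\cK^{[2]})+\ch(\cT^{[2]})=\ch(\Pi)+e^{-\eta-R}+\ch(\cM)+(\dim S-1)\,e^{-R}.
\end{equation}
By (\ref{pairs}), the left-hand side is the left-hand side of the formula in Proposition \ref{key}. It remains to determine $c_{1}(\cM)$.

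The spaces $K_{x}$ are defined at a general point of $J$, so they extend to a subbundle of $e_{1}^{*}\cN$ outside a closed subset of codimension at least $2$ in $J$. This subset meets $M$ in codimension at least $2$, because $\Lambda$ is general. Hence $\det\cK$ is the restriction of a line bundle on $J$. By Proposition \ref{barth} and the K\"unneth formula, $H^{2}(J)$ is spanned by $e_{1}^{*}H$, $e_{2}^{*}H$, $E$ and $\eta$. By Lemma \ref{family}$(i)$, it follows that $c_{1}(\cK)\in\QQ H+\QQ\eta$. This subspace is fixed by $\iota^{*}$ and contains $R$, $c_{1}(\cT)$ and $c_{1}(\Pi)$. The part of degree one of (\ref{chsum}) now shows that it contains $c_{1}(\cM)$. By (\ref{Mfibre}), $c_{1}(\cM)=-R+\lambda'\eta$ for some $\lambda'\in\QQ$. Since $\eta^{2}=0$, the right-hand side of (\ref{chsum}) equals
$$\ch(\Pi)+\big(\dim S+1+(\lambda'-1)\eta\big)\,e^{-R}.$$
This completes the proof of Proposition \ref{key}. \qed

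\small
\begin{thebibliography}{Ohn99}

\bibitem[Bar70]{Bar70} W. Barth, Transplanting cohomology classes in complex-projective space, Amer. J. Math. 92 (1970), 951--967.

\bibitem[Fed26]{Fed26} T. Fedorov, On dual varieties of smooth projective varieties, arXiv:2611.34498.

\bibitem[Fu08]{Fu08} B. Fu, Inductive characterizations of hyperquadrics, Math. Ann. 340 (2008), 185--194.

\bibitem[FR81]{FR81} T. Fujita and J. Roberts, Varieties with small secant varieties: the extremal case, Amer. J. Math. 103 (1981), 953--976.

\bibitem[Ful98]{Ful98} W. Fulton, Intersection Theory, second edition, Springer, 1998.

\bibitem[FL81]{FL81} W. Fulton and R. Lazarsfeld, Connectivity and its applications in algebraic geometry, Lecture Notes in Math. 862, Springer, 1981, 26--92.

\bibitem[IR08]{IR08} P. Ionescu and F. Russo, Varieties with quadratic entry locus, II, Compos. Math. 144 (2008), 949--962.

\bibitem[Kle74]{Kle74} S. L. Kleiman, The transversality of a general translate, Compos. Math. 28 (1974), 287--297.

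\bibitem[Lan96]{Lan96} J. M. Landsberg, On degenerate secant and tangential varieties and local differential geometry, Duke Math. J. 85 (1996), 605--634.

\bibitem[LV84]{LV84} R. Lazarsfeld and A. Van de Ven, Topics in the Geometry of Projective Space: Recent Work of F. L. Zak, DMV Seminar 4, Birkh\"auser, 1984.

\bibitem[Li15]{Li15} Q. Li, Quadro-quadric special birational transformations from projective spaces to smooth complete intersections, arXiv:1503.03385.

\bibitem[Nas14]{Nas14} O. Nash, $K$-theory, LQEL manifolds and Severi varieties, Geom. Topol. 18 (2014), 1245--1260.

\bibitem[Ohn99]{Ohn99} M. Ohno, On degenerate secant varieties whose Gauss maps have the largest images, Pacific J. Math. 187 (1999), 151--175.

\bibitem[Rus09]{Rus09} F. Russo, Varieties with quadratic entry locus, I, Math. Ann. 344 (2009), 597--617.

\bibitem[Zak93]{Zak93} F. L. Zak, Tangents and Secants of Algebraic Varieties, Transl. Math. Monogr. 127, Amer. Math. Soc., 1993.

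\end{thebibliography}

\end{document}
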